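# On Arnold's theorem, reversibility and a zero–one law for flows on translation surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Lebesgue measure of the set of parameters at which a family of nonlinear flows on a translation surface of genus $g\ge2$ is $C^{1+\delta}$-conjugate to a translation flow. On every hyperelliptic surface, we prove that this set has nearly full measure for *every* small reversible perturbation of the linear flows supported away from the singularities. No condition of finite codimension is needed. On an arbitrary surface, we prove a zero–one law for small perturbations which are analytic in the parameter: the set is either null or of nearly full measure. The second case occurs exactly when an explicit holomorphic function vanishes identically.

## 1. Introduction

Consider a small perturbation of the family of linear flows on the torus. By a theorem of Arnold [Ar], extended to finite smoothness by Herman [He], the perturbed flow is conjugate to a linear one for all parameters outside a set of small measure. Thus quasi-periodic motion is seen with high probability in any such family.

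In genus $g\ge 2$, Forni [F1] found that the cohomological equation has obstructions other than the mean. Marmi, Moussa and Yoccoz solved the equation, modulo these obstructions, for interval exchange maps (i.e.m.) of Roth type [MMY1]. They then showed that, for restricted Roth type and $r\ge2$, local $C^r$ conjugacy classes are submanifolds of finite codimension [MMY2]. Marmi, Ulcigrai and Yoccoz [MUY] weakened the Diophantine condition. Using [CE], they obtained Hölder solutions of the cohomological equation in almost every direction on any *given* surface with hyperbolic Kontsevich–Zorich cocycle. Further nonlinear results include the description of conjugacy classes in [FMM, Gh, GGY], rigidity in genus two [GU], and finite codimension stability of invariant surfaces [F3].

These nonlinear results fix the rotation number, and then either impose additional conditions or assume a topological conjugacy. They do not say how many parameters of a prescribed family are linearizable. Problem 5 of [MMY2] asks whether irrational rotation numbers have positive probability in a generic family, and suggests a negative answer in higher genus.

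We determine exactly which families, analytic in the parameter and close to the linear one, have a positive measure of linearizable parameters. Here *linearizable* means $C^{1+\delta}$-conjugate to a translation flow for some $\delta>0$. As for the simple deformations of [MMY2], perturbations are supported away from the singularities.

### 1.1. Reversible families

Suppose that the surface is hyperelliptic, as are all surfaces of genus two and all regular $2n$-gons with opposite sides glued. The hyperelliptic involution reverses every linear flow. We prove that **Arnold's theorem holds for all small smooth perturbations which keep this reversibility** (Theorem 3.5). Outside a set of parameters of arbitrarily small measure, the flow is linearizable, minimal and uniquely ergodic. The surface need not be typical, and nothing is assumed about its Lyapunov exponents. To our knowledge this is the first theorem of this kind in higher genus, apart from examples lifted from the torus or linearizable by construction.

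### 1.2. The zero–one law

To a family which is analytic and monotone in the parameter, on any translation surface, we associate a holomorphic function with values in $\mathbb C^g$, the *obstruction*.

- If the obstruction is not identically zero, then **almost no parameter is linearizable** (Theorem 3.4). This holds for perturbations of any size and involves no Diophantine condition.
- If it is identically zero and the perturbation is small, then **most parameters are linearizable** (Theorem 3.5).

For example, rotate all the linear vector fields by an angle $\psi(p)$ depending on the point $p$. An arbitrarily small bump $\psi$ can destroy linearizability in almost every direction. On a hyperelliptic surface, adding the mirror image of the bump restores it in most directions (Corollary 3.7).

Our results concern linearizability. We do not prove that almost every member of an obstructed family has a periodic orbit.

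### 1.3. Methods

We give the parameter a small imaginary part, so that the flow becomes a complex structure. In genus one this is the idea behind Arnold's complex rotation number (see [BG]). For linear flows it underlies [F1], from which we take the partial isometry $\partial\bar\partial^{-1}$ and the use of boundary values of holomorphic functions.

When the obstruction vanishes, each of these Riemann surfaces carries a canonical translation structure. These structures replace Rauzy–Veech renormalization. We control them with the non-divergence theorem of Minsky and Weiss [MW], a drift argument in the style of [EM, At], and Forni's spectral gap [F2]. Poincaré inequalities along Teichmüller rays were used by Treviño [Tr]. Cancellations due to the hyperelliptic involution were exploited, for other purposes, in [CFKU].

### 1.4. Outline of the paper

Section 2 contains notation and preliminary inequalities. In Section 3 we define the obstruction, state the theorems and derive their corollaries. Obstructed families are treated in Section 4 and unobstructed families in Section 5.

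## 2. Background material and notations

### 2.1. Translation surfaces and slopes

Let $M$ be a compact translation surface of genus $g\ge2$ and area one. Let $\omega=dx+i\,dy$ be its abelian differential and $\Sigma$ the set of zeros of $\omega$. Integrals of functions, divergences and the $L^2$ norm $\|\cdot\|$ refer to $dx\wedge dy$, unless stated otherwise. We write $\partial,\bar\partial=\frac12(\partial_x\mp i\partial_y)$. Smooth functions with compact support in $M\setminus\Sigma$ are dense in the Sobolev space $H^1$, so integration by parts produces no terms at $\Sigma$.

Fix a compact set $K\subset M\setminus\Sigma$. A *slope* is a function $m:M\to\mathbb C$ which is the sum of a constant and a $C^3$ function supported in $K$. Slopes form a Banach space for the $C^3$ norm $|\cdot|_3$, computed in flat coordinates. We set
$$Z_m=\partial_x+m\,\partial_y .$$

A *family* is a $C^2$ map $s\mapsto m_s$ from an interval to the real slopes. It is *monotone* if $\partial_sm_s>0$ on $M$. It is *analytic* if it extends to a holomorphic map $\zeta\mapsto m_\zeta$ on a complex neighbourhood of the interval; no analyticity on $M$ is required. The linear family is $m_s=s$.

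If $M$ is hyperelliptic with involution $j$, then $j^*\omega=-\omega$. We call $m$ *reversible* if $m\circ j=m$, that is, if $j_*Z_m=-Z_m$.

### 2.2. Linearizable slopes

**Definition 2.1.** A real slope $m$ is *linearizable* if $Z_m$ preserves an area form $e^\rho dx\wedge dy$ with $\rho:M\to\mathbb R$ Hölder continuous.

Equivalently, the form $dy':=e^\rho(dy-m\,dx)$ is closed. The charts $(x,y')$ then define a translation surface $M'$. It has the same cone angles as $M$: near $\Sigma$, where $m$ is constant, $y'$ is an increasing bi-Lipschitz function of $y-mx$ between consecutive separatrices.

The identity $M\to M'$ is bi-Lipschitz, is $C^{1+\delta}$ off $\Sigma$, and sends $Z_m$ to the horizontal unit vector field. In particular, the return maps of $Z_m$ are $C^{1+\delta}$-conjugate to standard i.e.m. By the Arzelà–Ascoli theorem, the set $\mathcal L$ of linearizable parameters of a family is an $F_\sigma$.

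### 2.3. Systoles and non-divergence

For a metric on $M$, let $\operatorname{sys}$ be the infimum of the lengths of paths with endpoints in $\Sigma$ which are not homotopic, relative to their endpoints, to a constant path. For a translation structure this is the length of the shortest saddle connection. Put
$$V=1+1/\operatorname{sys}.$$
In a stratum of translation surfaces of area one, the sets $\{V\le V_*\}$ are compact. We use the following two results.

**Masur's criterion** [Ma]. If the Teichmüller ray which contracts the horizontal direction returns to a compact subset of the stratum at arbitrarily large times, then the horizontal flow is minimal and uniquely ergodic.

**Non-divergence** [MW, Theorem 6.3]. There are $C,r_0>0$ and $\gamma\in(0,1]$, depending only on the topological type, with the following property. Let $M'$ have area one, let $(n_t)$ be a unipotent one-parameter subgroup of $SL(2,\mathbb R)$, let $J$ be an interval and let $0<r\le r_0$. Suppose every saddle connection has length at least $r$ on $n_tM'$ for some $t\in J$. Then for all $\xi>0$,
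$$|\{t\in J:\operatorname{sys}(n_tM')<\xi\}|\le C(\xi/r)^{2\gamma}|J| .$$

For $N\ge4$ let $G_t(x,y)=(N^{-1/2}x,\;N^{1/2}(y-tx))$. Then $G_tG_0^{-1}$ is a unipotent subgroup, and $\max_{|t|\le1/2}|G_tv|\ge N^{1/2}|v|/2$ for all $v$. Take $r=\min(r_0,N^{1/2}\operatorname{sys}(M')/2)$ and integrate the last inequality. This gives
$$\int_{-1/2}^{1/2}V(G_tM')^\gamma\,dt\le C\big(N^{-\gamma/2}V(M')^\gamma+1\big),\tag{2.1}$$
with $C$ independent of $N$. By scaling, (2.1) also holds for surfaces of area in $[e^{-2},e^2]$.

### 2.4. Two inequalities

**Lemma 2.2.** Consider a Riemannian metric of area one on $M\setminus\Sigma$ which is $e$-bi-Lipschitz to a translation structure with zero set $\Sigma$. If $w\in H^1$ vanishes on a set of area at least $1/2$, then for this metric
$$\|w\|\le CV\int|\nabla w|,$$
where $C$ is universal. Consequently $\|w\|\le CV\|\nabla w\|$ for all real $w\in H^1$ of mean zero.

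*Proof.* By the coarea formula, the first assertion follows from
$$\operatorname{length}(\partial\Omega)\ge cV^{-1}\min(|\Omega|,|M\setminus\Omega|)^{1/2}$$
for smooth domains $\Omega$ whose boundary avoids $\Sigma$. It suffices to prove this on a translation surface of area one.

Let $\ell=\operatorname{length}(\partial\Omega)$. We may assume $\ell<\min(1,\operatorname{sys})$. Every non-contractible closed curve has length at least $\operatorname{sys}$, so each component of $\partial\Omega$ bounds a disc. The curvature is non-positive, so these discs have total area at most $\ell^2/4\pi$. The complement of their union is connected and misses $\partial\Omega$. Hence the discs cover $\Omega$ or its complement, which proves the inequality.

For the second assertion, apply the first to the positive and negative parts of $w$ minus a median. ∎

The next lemma is a form of Forni's spectral gap [F2].

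**Lemma 2.3.** For every $V_*$ there is $C$ with the following property. On a translation surface in the stratum of $M$, with area in $[e^{-2},e^2]$ and $V\le V_*$, every real $L^2$ form $\vartheta=f_1dx+f_2dy$ satisfies
$$\|\vartheta\|\le C\Big(\|f_2\|+\Big|\int\vartheta\wedge dy\Big|+\sup_{\|dw\|=1}|\langle\vartheta,dw\rangle|+\sup_{\|dw\|=1}\Big|\int\vartheta\wedge dw\Big|\Big).$$
Here coordinates and norms are those of the given surface.

*Proof.* The last two terms are the norms of the exact and coexact parts of $\vartheta$. By the Hodge decomposition we may therefore assume that $\vartheta$ is harmonic. Then $f=f_1-if_2$ is meromorphic. If $f_2=0$, then $f$ is constant, and it vanishes if also $\int\vartheta\wedge dy=0$. So the quadratic form
$$\|f_2\|^2+\Big(\int\vartheta\wedge dy\Big)^2=\tfrac12\Big(\|\vartheta\|^2-\operatorname{Re}\int f^2\Big)+\Big(\int\vartheta\wedge dy\Big)^2$$
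is positive definite on harmonic forms. It is continuous on the Hodge bundle, $\int f^2$ being the form in the variational formula of [F2]. Compactness gives a uniform constant. ∎

## 3. The obstruction and the main results

### 3.1. Complex slopes

For $v\in H^1$ we have $\|\partial v\|=\|\bar\partial v\|$. The space $\bar\partial H^1$ is closed in $L^2$. By Weyl's lemma, its orthogonal complement is the $g$-dimensional space
$$\mathcal H=\{\bar f:\ f\omega\text{ is a holomorphic 1-form on }M\}.$$
Let $P$ be the orthogonal projection onto $\mathcal H$. Let $S$ be the partial isometry of $L^2$ defined by $S\bar\partial v=\partial v$ and $S|_{\mathcal H}=0$.

Let $m$ be a slope with $\operatorname{Im}m>0$ on $M$. Then
$$Z_m=(1-im)(\bar\partial-\mu\partial),\qquad \mu=-\frac{1+im}{1-im},\qquad 1-|\mu|^2=\frac{4\operatorname{Im}m}{|1-im|^2}.$$
Define $\Pi_m:L^2\to\mathcal H$ and the *obstruction* $\nu(m)\in\mathcal H$ by
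$$\Pi_mh=P(1-\mu S)^{-1}\frac{h}{1-im},\qquad \nu(m)=\Pi_m(\partial_ym).$$
Both depend holomorphically on $m$.

**Lemma 3.1.** The equation $Z_mv=h$ has a solution $v\in H^1$ if and only if $\Pi_mh=0$. Moreover $\|\Pi_m\|\le(1-\|\mu\|_\infty^2)^{-1/2}$.

*Proof.* The equation is equivalent to
$$\bar\partial v=(1-\mu S)^{-1}\frac h{1-im},\tag{3.1}$$
which gives the first claim. For $k\in\mathcal H$ put $a=(1-S^*\bar\mu)^{-1}k$. The sum $a=k+S^*\bar\mu a$ is orthogonal, so $(1-\|\mu\|_\infty^2)\|a\|^2\le\|k\|^2$. Since $|1-im|\ge1$, this bounds the adjoint of $\Pi_m$. ∎

Suppose $\nu(m)=0$, and let $F\in H^1$ be the solution of
$$Z_mF=-\partial_ym,\qquad\int F=0.\tag{3.2}$$
By (3.1), $F$ varies holomorphically along any holomorphic curve of such slopes. By elliptic regularity it is $C^2$ off $\Sigma$. Near a zero of $\omega$ of order $n-1$ the slope is constant, and $F$ is a holomorphic function of $(y-mx)^{1/n}$; the singularity is removable because $F\in H^1$.

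Equation (3.2) says that $e^F(dy-m\,dx)$ is closed. This form is therefore a translation structure in the same stratum as $M$.

**Lemma 3.2.** If $M$ is hyperelliptic and $m$ is reversible, then $\nu(m)=0$.

*Proof.* All holomorphic 1-forms are odd under $j$, so $\mathcal H$ consists of even functions. Both $\partial$ and $\bar\partial$ reverse parity, so $S$ preserves it. The functions $m$ and $\mu$ are even and $\partial_ym$ is odd. Hence $\nu(m)$ is the projection onto $\mathcal H$ of an odd function. ∎

### 3.2. Statement of the results

In an analytic monotone family, $\operatorname{Im}m_\zeta>0$ when $\zeta$ is in the upper half-plane and close to the parameter interval.

**Definition 3.3.** Such a family is *unobstructed* if the holomorphic function $\zeta\mapsto\nu(m_\zeta)$ vanishes identically, and *obstructed* otherwise.

**Theorem 3.4.** On any translation surface, the linearizable parameters of an obstructed analytic monotone family have Lebesgue measure zero.

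**Theorem 3.5.** Given $M$, $K$ and $\tau>0$, there is $\eta>0$ with the following property. Let $(m_s)_{s\in[0,1]}$ be a family with $|\partial_s^l(m_s-s)|_3\le\eta$ for $l=0,1,2$. Assume one of the following:

1. $M$ is hyperelliptic and every $m_s$ is reversible;
2. the family extends holomorphically to $|\zeta|<4$ with $|m_\zeta-\zeta|_3\le\eta$, and is unobstructed.

Then, for all $s$ outside a set of measure at most $\tau$, the slope $m_s$ is linearizable and its flow is minimal and uniquely ergodic.

We first draw two consequences. The first is immediate from the theorems and Cauchy's estimates.

**Corollary 3.6 (Zero–one law).** Given $M$, $K$ and $\tau>0$, there is $\eta>0$ such that every analytic family with $\sup_{|\zeta|<4}|m_\zeta-\zeta|_3\le\eta$ satisfies
$$|\mathcal L\cap[0,1]|=0\ \text{ if it is obstructed},\qquad|\mathcal L\cap[0,1]|\ge1-\tau\ \text{ if it is unobstructed}.$$

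### 3.3. Rotated vector fields

Let $\psi$ be a real $C^3$ function supported in $K$ with $|\psi|<\pi/2$. Let $\mathcal L(\psi)$ be the set of angles $\phi$ for which
$$\cos(\phi+\psi)\,\partial_x+\sin(\phi+\psi)\,\partial_y$$
preserves an area form with positive Hölder density.

**Corollary 3.7.**

(a) If $\int(e^{2i\psi}-1)\,\partial f\ne0$ for some holomorphic 1-form $f\omega$, then $|\mathcal L(\psi)|=0$.

(b) If $M$ is hyperelliptic, then $|\mathcal L(\psi)|\to2\pi$ as $|\psi|_3\to0$ among functions with $\psi\circ j=\psi$.

*Proof.* For $s=\tan\phi$ and $\phi$ near $0$, the field is a positive multiple of $Z_{m_s}$, where
$$m_\zeta=\frac{\zeta+\tan\psi}{1-\zeta\tan\psi}.$$
Other angles are reached by rotating the flat coordinates. This only multiplies the integral in (a) by a non-zero constant.

For small $\psi$ the formula is valid for $s\in[0,1]$. So (b) follows from Theorem 3.5, applied to eight arcs of length $\pi/4$.

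For (a), note that $\operatorname{Im}m_\zeta>0$ on the whole upper half-plane. At $\zeta=i$ we have $m_\zeta\equiv i$ and $\partial_\zeta m_\zeta=e^{2i\psi}$. The derivative of $\nu(m_\zeta)$ at $i$ is therefore $\frac12P\partial_y(e^{2i\psi})$. Its scalar product with $\bar f$ is $-\frac i2\int(e^{2i\psi}-1)\partial f\neq0$. Theorem 3.4 applies. ∎

Since $g\ge2$, we can choose $f$ non-constant, and a small disc on which $\partial f$ is close to a non-zero constant. Every small non-zero $\psi\ge0$ supported in this disc satisfies (a), while on a hyperelliptic surface $\psi+\psi\circ j$ falls under (b). As $\nu$ is analytic, this example also shows that obstructed families are open and dense among those of Corollary 3.6, provided $K$ has non-empty interior.

## 4. Obstructed families

**Proposition 4.1.** Let $s$ be a linearizable parameter of an analytic monotone family, with $\rho$ Hölder of exponent $\delta\in(0,1)$. Then $\|\nu(m_\zeta)\|=O((\operatorname{Im}\zeta)^{\delta/2})$ as $\zeta\to s$ non-tangentially.

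*Proof of Theorem 3.4.* By the Luzin–Privalov theorem [Ko], a holomorphic function on a half-disc with non-tangential limit zero on a subset of positive measure of the diameter vanishes identically. If $|\mathcal L|>0$, the proposition lets us apply this to the coordinates of $\nu(m_\zeta)$. ∎

*Proof of Proposition 4.1.* Put $m=m_s$ and $\varepsilon=\operatorname{Im}\zeta$, so that $|m_\zeta-m|_3=O(\varepsilon)$. By monotonicity and Lemma 3.1, for every $v\in H^1$,
$$\|\nu(m_\zeta)\|\le C\varepsilon^{-1/2}\|Z_{m_\zeta}v+\partial_ym_\zeta\|.\tag{4.1}$$
We obtain $v$ by smoothing $\rho$ across the flow.

Work in the charts $(x,y')$ of the surface $M'$ of §2.2. In these charts $Z_m$ is the horizontal derivative and $\partial_y=e^\rho\partial_{y'}$. Invariance of $e^\rho dx\wedge dy$ means that $\rho$ is $C^1$ along the flow, with
$$Z_m\rho=D:=-\partial_ym.$$
The function $D$ is supported in $K$ and is $C^{1+\delta}$ on $M'$.

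Let $d$ be the distance to $\Sigma$ for the flat metric $\varepsilon\,dx^2+\varepsilon^{-1}dy'^2$, and put $r=\frac12\varepsilon^{1/2}\min(1,d)$. Then
$$|Z_mr|\le\varepsilon,\qquad|\partial_{y'}r|\le1,$$
and the vertical segment of $M'$ with centre $p$ and half-length $r(p)$ avoids $\Sigma$. This metric has the same area form and cone angles as $M'$. So $\{d\le t\}$ has area at most $Ct^2$, uniformly in $\varepsilon$, and
$$\int r^{2\delta-2}\le C\varepsilon^{\delta-1}.\tag{4.2}$$

Let $\chi$ be a smooth even probability density supported in $(-1,1)$, and set
$$v(p)=\int\rho\big(p+(0,t\,r(p))\big)\chi(t)\,dt .$$
The convolution of a $\delta$-Hölder function at scale $r$ has derivatives $O(r^{\delta-1})$ with respect to both the point and the scale. Since $\chi$ is even, the convolution of $D$ differs from $D$ by $O(r^{1+\delta})$. As $r^2\le\varepsilon$, we get
$$\partial_yv=O(r^{\delta-1}),\qquad Z_mv-D=O(\varepsilon r^{\delta-1}).$$
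In particular $v\in H^1$, by (4.2). Moreover
$$Z_{m_\zeta}v+\partial_ym_\zeta=(Z_mv-D)+(m_\zeta-m)\partial_yv+\partial_y(m_\zeta-m)=O(\varepsilon r^{\delta-1}).$$
By (4.2) this has norm $O(\varepsilon^{(1+\delta)/2})$. Inequality (4.1) concludes the proof. ∎

## 5. Unobstructed families

We now prove Theorem 3.5. The invariant density will be the limit of $e^F$ as the complex parameter descends to the real axis.

An integer $N\ge4$ will be fixed in §5.4. Constants $C$ and $O(\cdot)$ may depend on $M$, $K$ and $N$, but not on $\eta$, the parameter or the level $k$. The number $\eta$ is chosen last, small in terms of all other constants.

### 5.1. The renormalized surfaces

Fix $s\in[0,1]$. For $|\lambda-s|<2$ put $m(\lambda)=m_s+(\lambda-s)\partial_sm_s$ in case (1), and $m(\lambda)=m_\lambda$ in case (2). In both cases $m(\lambda)$ is holomorphic in $\lambda$, real for real $\lambda$, and
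$$|m(\lambda)-m_s-(\lambda-s)\partial_sm_s|_3\le\eta|\lambda-s|^2.\tag{5.1}$$

Let $\operatorname{Im}\lambda>0$ and $m=m(\lambda)$. The function $b=\operatorname{Im}m/\operatorname{Im}\lambda$ satisfies $|b-1|_3\le\eta$. Also $\nu(m)=0$, by Lemma 3.2 or by assumption. Let $F=F_\lambda$ solve (3.2), and set
$$R=\operatorname{Re}F+\tfrac12\log b,\qquad\Psi=\operatorname{Im}F.$$
Introduce the frame and dual coframe
$$X=(\operatorname{Im}m)^{-1/2}(\partial_x+\operatorname{Re}m\,\partial_y),\qquad Y=(\operatorname{Im}m)^{1/2}\partial_y,$$
$$\alpha=(\operatorname{Im}m)^{1/2}dx,\qquad\beta=(\operatorname{Im}m)^{-1/2}(dy-\operatorname{Re}m\,dx).$$
Then $\alpha\wedge\beta=dx\wedge dy$. By §3.1, the form
$$i(\operatorname{Im}\lambda)^{-1/2}e^F(dy-m\,dx)=e^{R+i\Psi}(\alpha+i\beta)\tag{5.2}$$
defines a translation surface $M_\lambda$. Its closedness reads
$$XR+\operatorname{div}X=Y\Psi,\qquad YR+\operatorname{div}Y=-X\Psi.\tag{5.3}$$

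Let $\mathcal D(v,w)=\int(Xv\,Xw+Yv\,Yw)$ be the Dirichlet form of $M_\lambda$, and write $\mathcal D(v)=\mathcal D(v,v)$. Substitute (5.3) in $\mathcal D(\Psi,w)$, use $\int dR\wedge dw=0$, and integrate by parts. For all real $w\in H^1$ this gives
$$\mathcal D(\Psi,w)=\int\kappa w,\qquad\kappa:=X(\operatorname{div}Y)-Y(\operatorname{div}X).\tag{5.4}$$
In particular $\int\kappa=0$. The powers of $\operatorname{Im}\lambda$ cancel in $\kappa$. It is thus a smooth function of the 2-jets of $\operatorname{Re}m$ and $b$, which vanishes when their derivatives vanish. So $\kappa$ is supported in $K$ and $\|\kappa\|_{C^1}\le C\eta$.

At *level* $k\ge0$ we write $\varepsilon=N^{-k}$. A subscript $k$ denotes the objects at $\lambda_k=s+i\varepsilon$. Let $V_k=V_k(s)$ be the quantity $V$ of the metric $\alpha_k^2+\beta_k^2$. The domain
$$B_k=\{\lambda:\ |\lambda-s|<2\varepsilon,\ \operatorname{Im}\lambda>\varepsilon/2N\}$$
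contains $\lambda_k$ and $\lambda_{k+1}$. For $\lambda\in B_k$, (5.1) gives, in the $C^3$ norm,
$$\operatorname{Re}m=m_s+(\operatorname{Re}\lambda-s)\partial_sm_s+O(\eta\varepsilon^2),\qquad b=\partial_sm_s+O(\eta\varepsilon).\tag{5.5}$$
Hence
$$C^{-1}\mathcal D_k\le\mathcal D_\lambda\le C\mathcal D_k,\qquad\|\kappa_\lambda-\kappa_k\|_\infty\le C\eta\varepsilon.\tag{5.6}$$

We measure the nonlinearity at level $k$ in a weak norm. For real $h\in L^2$ let
$$Q_k(h)^2=\min_{v\in H^1}\big(\|h-X_kv\|^2+\|Y_kv\|^2+\|v\|^2\big),$$
the minimum being over real $v$. Then $Q_k$ satisfies the triangle inequality and $Q_k(h)\le\|h\|$. Put
$$h_k=\kappa_ke^{-R_k},\qquad q_k=Q_k(h_k)+(\eta\varepsilon)^{1/2}.$$

**Definition 5.1.** Let $0<\sigma\le1$. Level $k$ is *$\sigma$-controlled* if $\|R_k\|_\infty\le1$ and $\|\Psi_k\|_\infty\le\sigma$.

At a controlled level we have $q_k\le C\eta^{1/2}\le1$, and Lemma 2.2 applies to $\alpha_k^2+\beta_k^2$.

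At level $0$, (3.1) gives $\|F_0\|_{H^1}\le C\eta$. Interior elliptic estimates near $K$, and the maximum principle on $M\setminus K$, then give
$$\|R_0\|_\infty+\|\Psi_0\|_\infty\le C\eta.\tag{5.7}$$

### 5.2. Comparing consecutive levels

**Lemma 5.2.** If level $k$ is $1$-controlled, then
$$\mathcal D_k(\Psi_k)^{1/2}\le CV_kq_k,\tag{5.8}$$
$$\|R_{k+1}-R_k\|\le CV_k^2q_k,\tag{5.9}$$
$$\|R_{k+1}-R_k\|_\infty+\|\Psi_{k+1}\|_\infty\le CV_k^2q_k^{1/2}.\tag{5.10}$$

*Proof.* We omit the subscript $k$. Let $v$ be the minimizer for $Q(h)$. By (5.3),
$$\operatorname{div}(e^R\Psi X)=e^R(X\Psi+\Psi\,Y\Psi).$$
Hence (5.4) gives
$$\mathcal D(\Psi)=\int he^R\Psi=\int(h-Xv)e^R\Psi-\int ve^R(X\Psi+\Psi\,Y\Psi)\le Cq\big(\|\Psi\|+\mathcal D(\Psi)^{1/2}\big).$$
Since $\Psi$ has mean zero, Lemma 2.2 yields (5.8).

Now let $\lambda\in B_k$. By (5.4) and (5.6),
$$\mathcal D_\lambda(\Psi_\lambda)=\mathcal D(\Psi,\Psi_\lambda)+\int(\kappa_\lambda-\kappa)\Psi_\lambda\le CVq\,\mathcal D(\Psi_\lambda)^{1/2}.$$
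Therefore
$$\|\Psi_\lambda\|\le CV^2q.\tag{5.11}$$

Next we bound $\Psi_\lambda$ uniformly. Let $c$ be a median of $\Psi_\lambda$. For $t\ge0$ put
$$w_t=(\Psi_\lambda-c-t)_+,\qquad\varphi(t)=\int w_t,\qquad a(t)=|\{w_t>0\}|.$$
Then $\varphi'=-a$ almost everywhere. Testing (5.4) with $w_t$ gives $\mathcal D(w_t)\le C\varphi(t)$. By Lemma 2.2 and the Cauchy–Schwarz inequality,
$$\varphi\le a^{1/2}\|w_t\|\le CVa\,\mathcal D(w_t)^{1/2}\le CVa\,\varphi^{1/2}.$$
Thus $(\varphi^{1/2})'\le-1/(CV)$ as long as $\varphi>0$, and $\varphi$ vanishes for $t\ge CV\varphi(0)^{1/2}$. Since $c$ is a median, $\varphi(0)\le\int|\Psi_\lambda|\le CV^2q$. The same argument applies to $-\Psi_\lambda$. As $\Psi_\lambda$ has mean zero,
$$\|\Psi_\lambda\|_\infty\le CV^2q^{1/2}.\tag{5.12}$$

Finally, every holomorphic function $\Phi$ on $B_k$ satisfies
$$|\Phi(\lambda_{k+1})-\Phi(\lambda_k)|\le C\sup_{B_k}|\operatorname{Im}\Phi|.$$
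This follows from the gradient estimate for harmonic functions, and by scaling the constant is independent of $k$. Apply it to $\Phi(\lambda)=\int F_\lambda w$ for bounded real $w$. By duality, the bounds (5.11) and (5.12) pass to $F_{k+1}-F_k$. By (5.5), $\log b$ changes by only $O(\eta\varepsilon)$. This proves (5.9) and (5.10). ∎

### 5.3. Decay of the nonlinearity

**Proposition 5.3.** Given $L\ge1$ and $\sigma_0\in(0,1]$, there is $\theta<1$ such that the following holds for small $\eta$. Suppose that
$$\sum_{l<k}V_l^{\gamma/2}\le Lk\qquad\text{for all }k\le n.\tag{5.13}$$
Then every level $k\le n$ is $\sigma_0$-controlled, and $q_k\le C\eta^{1/2}\theta^{k/4}$.

The proof rests on the following contraction estimate.

**Lemma 5.4.** For every $V_*$ there are $\theta\in[\frac12,1)$, $\sigma\in(0,1]$ and $C_*$ with the following property. If levels $k$ and $k+1$ are $\sigma$-controlled, then
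$$q_{k+1}\le(\theta_k+C_*\eta^{1/2}V_k^2)\,q_k,$$
where $\theta_k=\theta$ if $V_k\le V_*$ and $\theta_k=1$ otherwise.

*Proof.* We again omit the subscript $k$. Let $v$ be the minimizer for $Q=Q(h)$, and put
$$u=h-Xv,\qquad E^2=\|Yv\|^2+\|v\|^2.$$
Thus $Q^2=\|u\|^2+E^2$.

*Step 1: changing level.* Use $v'=N^{-1/2}v$ as a competitor at level $k+1$. By (5.5),
$$X_{k+1}v'=Xv+O(\eta\varepsilon)(|Xv|+|Yv|),\qquad Y_{k+1}v'=N^{-1}(1+O(\eta\varepsilon))Yv.$$
The norms of $Xv$ and $Yv$ are at most $2\|h\|\le C\eta$. So
$$Q_{k+1}(h)\le(Q^2-E^2/2)^{1/2}+C\eta\varepsilon.$$
By (5.6) and (5.9), $\|h_{k+1}-h\|\le C\eta\varepsilon+C\eta V^2q$. Since $\eta\varepsilon\le\eta^{1/2}q$ and $N\ge4$,
$$q_{k+1}\le(Q^2-E^2/2)^{1/2}+\tfrac12(\eta\varepsilon)^{1/2}+C\eta^{1/2}V^2q.\tag{5.14}$$
This proves the lemma when $V>V_*$.

*Step 2: a lower bound for $E$.* Suppose $V\le V_*$, and let constants depend on $V_*$. We apply Lemma 2.3 on $M_k$ to the form
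$$\vartheta=h\alpha-dv=u\alpha-(Yv)\beta,$$
whose norm is at least $\|u\|$. Write (5.2) as $d\hat x+i\,d\hat y$. We estimate the four terms in the lemma.

(i) The $d\hat y$-component of $\vartheta$ is $e^{-R}(u\sin\Psi-Yv\cos\Psi)$. Its norm on $M_k$ is at most $\sigma\|u\|+E$.

(ii) Since $\int\kappa=0$,
$$\int\vartheta\wedge d\hat y=\int he^R\cos\Psi=\int\kappa(\cos\Psi-1).$$
This is $O(\eta q)$ by (5.11).

(iii) The Euler–Lagrange equation for $v$ is $\langle\vartheta,dw\rangle=\int vw$. In particular $\int v=0$. Lemma 2.2 then gives $|\langle\vartheta,dw\rangle|\le CE\|dw\|$.

(iv) We have $\int\vartheta\wedge dw=\int h\,Yw=-\int w\operatorname{div}(hY)$. By (5.3),
$$\operatorname{div}(hY)=e^{-R}(Y\kappa+\kappa X\Psi+2\kappa\operatorname{div}Y).$$
Here $Y\kappa$ and $\operatorname{div}Y$ are $O(\eta\varepsilon^{1/2})$. By (5.8), the norm of $\operatorname{div}(hY)$ is $O(\eta^{1/2}q)$, and its mean is zero. Hence $|\int\vartheta\wedge dw|\le C\eta^{1/2}q\|dw\|$.

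Lemma 2.3 now gives $\|u\|\le C(\sigma\|u\|+E+\eta^{1/2}q)$, with $C$ independent of $\sigma$. Choosing $\sigma\le1/(2C)$, we get
$$Q\le C'(E+\eta^{1/2}q)$$
for some $C'\ge1$.

*Step 3: conclusion.* Put $\theta^2=1-1/(8C'^2)$. If $E\ge Q/(2C')$, the first term in (5.14) is at most $\theta Q$. Otherwise it is at most $Q\le2C'\eta^{1/2}q$. In both cases the lemma follows. ∎

*Proof of Proposition 5.3.* Apply Lemma 5.4 with $V_*=(2L)^{2/\gamma}$, and decrease $\sigma$ so that $\sigma\le\sigma_0$. By (5.7), level $0$ is $\sigma$-controlled and $q_0\le C\eta^{1/2}$.

Let $k<n$. Assume that all levels $l\le k$ are $\sigma$-controlled and satisfy $q_l\le q_0\theta^{l/4}$. By (5.13), $V_l\le(L(l+1))^{2/\gamma}$ for $l\le k$. So (5.10) gives
$$\|R_{k+1}\|_\infty+\|\Psi_{k+1}\|_\infty\le C\eta+C\eta^{1/4}\sum_{l\ge0}(L(l+1))^{4/\gamma}\theta^{l/8}.$$
This is at most $\sigma$ when $\eta$ is small, independently of $k$. Hence level $k+1$ is $\sigma$-controlled.

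By (5.13), at least half of the indices $l\le k$ satisfy $V_l\le V_*$. Use Lemma 5.4 and the inequality $\log(1+t)\le(4/\gamma)t^{\gamma/4}$:
$$q_{k+1}\le q_0\,\theta^{(k+1)/2}\prod_{l\le k}(1+2C_*\eta^{1/2}V_l^2)\le q_0\,\theta^{(k+1)/2}\exp\Big(\tfrac4\gamma(2C_*\eta^{1/2})^{\gamma/4}L(k+1)\Big).$$
For small $\eta$, again independently of $k$, this is at most $q_0\theta^{(k+1)/4}$. ∎

### 5.4. The measure of the good parameters

**Proposition 5.5.** For a suitable $N$ there is $L$ such that, for small $\eta$, condition (5.13) holds for every $n$, for all parameters outside a set of measure at most $\tau$.

*Proof.* Let $\mathcal F_k$ be the partition of $[0,1)$ into $N^k$ equal half-open intervals. Let $c_k(s)$ be the centre of the interval containing $s$, and put
$$U_k(s)=V_k(c_k(s))^{\gamma/2}.$$
The coframes of level $k$ at $s$ and at $c_k(s)$ differ by a bounded matrix with bounded inverse. So $V_k(s)^{\gamma/2}\le C_1U_k(s)$. Expectations below refer to Lebesgue measure.

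*Step 1: a drift inequality.* Let $I\in\mathcal F_k$ have centre $c$, and suppose level $k$ is $\sigma_0$-controlled at $c$. The $N$ subintervals of $I$ have centres $c+t\varepsilon$, where $t$ runs over the midpoints of $N$ equal subintervals of $[-\frac12,\frac12]$.

From the definitions, the coframe of level $k+1$ at $c+t\varepsilon$ is $(G_t+O(\eta))(\alpha,\beta)$, where $(\alpha,\beta)$ is the coframe of level $k$ at $c$. By (5.2), the flat coframe of $G_tM_k$ is $e^{R_k}(G_t+O(\sigma_0))(\alpha,\beta)$. If $\sigma_0$ and $\eta$ are small in terms of $N$, the two metrics are $2e$-bi-Lipschitz.

Moreover, $V(G_tM_k)$ changes by a factor of at most $2$ when $t$ changes by at most $1/2N$. Therefore (2.1) gives
$$\mathbb E(U_{k+1}^2\mid I)\le C_0(N^{-\gamma/2}U_k^2+1),$$
with $C_0$ *independent of $N$*. Fix $N\ge4$ with $C_0N^{-\gamma/2}\le1/4$, and then fix $\sigma_0$. On such an interval $I$,
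$$\mathbb E(U_{k+1}^2\mid I)\le\tfrac14U_k^2+C_0.\tag{5.15}$$

*Step 2: stopping.* Choose $A\ge2C_0$ such that $U_0^2\le A$ for all small $\eta$. Put $\ell=(2A/\tau)^{1/2}$ and $L_0=2\sqrt A+4\ell$. Consider the stopping time
$$T=\inf\Big\{n:\ \sum_{k\le n}U_k>L_0(n+1)\Big\}.$$
Take $\eta$ small enough for Proposition 5.3 with $L=\max(1,C_1L_0)$ and this $\sigma_0$. If $T>k$ on $I\in\mathcal F_k$, then level $k$ is $\sigma_0$-controlled at the centre of $I$, so (5.15) holds.

The variables $W_k=U_k\mathbf 1_{T\ge k}$ therefore satisfy
$$\mathbb E(W_{k+1}^2\mid\mathcal F_k)\le\tfrac14W_k^2+C_0.$$
It follows that
$$\mathbb EW_k^2\le A,\qquad\mathbb E(W_{k+1}\mid\mathcal F_k)\le\tfrac12W_k+\sqrt A.$$

Let $d_k=W_k-\mathbb E(W_k\mid\mathcal F_{k-1})$. The martingale $\sum_{k=1}^nd_k/k$ has variance at most $2A$. By Doob's inequality it stays in $[-\ell,\ell]$ for all $n$, outside a set of measure at most $\tau$. Off this set, summation by parts gives $\sum_{k=1}^nd_k\le2n\ell$. Hence
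$$\sum_{k\le n}W_k\le\tfrac12\sum_{k<n}W_k+(n+1)\sqrt A+2n\ell,$$
so that $\sum_{k\le n}W_k\le L_0(n+1)$ for all $n$.

If $T$ were finite, this would fail at $n=T$. So $T=\infty$ off the exceptional set, and (5.13) holds there for every $n$. ∎

### 5.5. Proof of Theorem 3.5

Let $s$ satisfy (5.13) for every $n$. Then $V_k$ grows at most polynomially. By Proposition 5.3, (5.10) and (5.5), the functions $F_k$ converge uniformly, at a geometric rate, to a real function $\rho$. The closed forms $e^{F_k}(dy-m(\lambda_k)dx)$ converge uniformly to $e^\rho(dy-m_s\,dx)$, which is therefore closed.

*Hölder regularity.* Let $n_0-1$ be the largest order of a zero of $\omega$. We claim that for large $k$,
$$|\nabla F_k(p)|\le C\varepsilon^{-4}\operatorname{dist}(p,\Sigma)^{-1+1/n_0},\tag{5.16}$$
where the gradient and distance are those of $M$. Write $m=m(\lambda_k)$, and recall that the $F_k$ are uniformly bounded.

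Suppose first that $p$ is within distance $\varepsilon^2$ of a zero of order $n-1$, taken as origin. There $F_k$ is a bounded holomorphic function of $z^{1/n}$ on $\{|z|<\varepsilon/C\}$, where $z=y-mx$. We have
$$\varepsilon\operatorname{dist}(p,\Sigma)/C\le|z(p)|\le C\varepsilon^2.$$
Cauchy's estimate gives $|\nabla F_k(p)|\le C\varepsilon^{-1}\operatorname{dist}(p,\Sigma)^{-1+1/n}$.

Otherwise take $p$ as origin and use the coordinate $z=\varepsilon^{-4}(y-m(p)x)$. The unit disc in $z$ has diameter $O(\varepsilon^3)$ in $M$, so it avoids $\Sigma$. On this disc, (3.2) becomes
$$\partial_{\bar z}F_k+\frac{m-m(p)}{m-\overline{m(p)}}\,\partial_zF_k=-\frac{\varepsilon^4\,\partial_ym}{m-\overline{m(p)}}.$$
The denominators have size comparable to $\varepsilon$. So the coefficient and the right-hand side are $O(\varepsilon^2)$ in the $C^1$ norm of the disc. The interior Schauder estimate gives $|\nabla F_k(p)|\le C\varepsilon^{-4}$. This proves (5.16).

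Integrating (5.16) along geodesics shows that $F_k$ is Hölder of exponent $1/n_0$, with constant $CN^{4k}$. Thus, for some $\theta'<1$ and all large $k$,
$$|\rho(p)-\rho(p')|\le C_2\big(\theta'^k+N^{4k}\operatorname{dist}(p,p')^{1/n_0}\big).$$
Choosing $k$ so that the two terms are comparable shows that $\rho$ is Hölder. Hence $m_s$ is linearizable.

*Unique ergodicity.* Let $M'$ be the linearizing surface, with charts $(x,y')$. By (5.5), the metric $\alpha_k^2+\beta_k^2$ is bi-Lipschitz to $\varepsilon\,dx^2+\varepsilon^{-1}dy'^2$, uniformly in $k$. By (5.13), $V_k$ is bounded along a subsequence. So the Teichmüller ray of $M'$ which contracts the horizontal direction returns to a compact set at arbitrarily large times. By Masur's criterion, the flow is minimal and uniquely ergodic. ∎
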